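\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\sph}{\mathbb S}
\newcommand{\Sp}{\mathscr S}
\newcommand{\bSp}{\overline{\mathscr S}{}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rh}{rh}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Loc}{Loc}
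\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}

\title{Polynomial representatives of the stable homotopy groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14P25, 14F42, 55Q45}

\begin{document}
\begin{abstract}
We prove that every element of every stable homotopy group of spheres is represented by a real polynomial map between unit spheres. More precisely, for each $j\geq1$ there is an infinite arithmetic progression of dimensions $k$ for which polynomial maps are dense among smooth maps $\sph^{k+j}\to\sph^k$. The proof rests on a general motivic criterion for a map from a compact real algebraic set into a sphere to become polynomial after suspension.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\sph^n\subset\R^{n+1}$ be the unit sphere. A map between real algebraic sets is \emph{polynomial} if it extends to a polynomial map of the ambient spaces. It is \emph{regular} if we also allow denominators without zeros on the source.

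\subsection{Motivation}
A basic realisation problem asks which elements of $\pi_n(\sph^k)$ have algebraic representatives. For regular maps it is studied in \cite{BK,Ban1}. It is also one of the questions behind Banecki's invariants of complexifications \cite{Ban2}, from which this work started. The polynomial version goes back to the 1960s and is much more rigid:

\begin{thm}[Wood \cite{Wood}]\label{thm:wood}
If a power of two lies in the interval $(k,n]$, then every polynomial map $\sph^n\to\sph^k$ is constant.
\end{thm}

In particular, a polynomial class need not stay polynomial after suspension. Positive results have come from explicit formulas. Normed bilinear maps give some elements of the image of $J$. The problem for $\pi_n(\sph^n)$ was solved by Wood \cite{Wood} for odd $n$. For even $n$ it was solved by Turiel \cite{Tur} in odd degrees and recently by Qian and Tang \cite{QT} in all degrees.

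Results covering all homotopy classes are known for weaker notions of a polynomial representative. Baum \cite{Baum} represented every stable class by a quadratic map $\sph^n\to\R^{k+1}\setminus\{0\}$, which need not take values in the sphere. Over $\C$ one has the following:

\begin{thm}[Asok, Bachmann and Hopkins \cite{ABH}]
Every element of $\pi_n(\sph^k)$ is represented by a morphism between the complex affine quadrics $\sum x_i^2=1$ of dimensions $n$ and $k$.
\end{thm}

These morphisms need not preserve real points, and by Theorem \ref{thm:wood} they often cannot.

\subsection{Results}
We solve the real problem for all stable classes.

\begin{thm}\label{thm:main}
For every $j\geq1$ there is an infinite arithmetic progression of integers $k>j+1$ such that polynomial maps are dense in $\mathcal C^\infty(\sph^{k+j},\sph^k)$. In particular, every element of the stable stem $\pi_j^s$ is represented by a real polynomial map between unit spheres.
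\end{thm}

Theorem \ref{thm:wood} shows that some restriction on $k$ is necessary. We do not show that it is the only restriction, and we give no bound on $k$ or on the degrees of the maps.

The main step works for general sources. Call an integer $K$ \emph{generic} if $2^a+3\leq K<2^{a+1}$ for some $a\geq4$. We call a continuous map into $\sph^K$ \emph{motivic} if it comes from a stable motivic map into the real quadric $\sum x_i^2=1$; see Definition \ref{def:motivic}.

\begin{thm}\label{thm:criterion}
Let $Y$ be a smooth irreducible affine $\R$-variety with nonempty compact real locus. Let $K$ be generic and let $f:Y(\R)\to\sph^K$ be motivic. Then for infinitely many $L$ the map
\[
f\wedge\mathrm{id}:Y(\R)\times\sph^L\to\sph^{K+L}
\]
is homotopic to a polynomial map which is constant on $Y(\R)\times\{*\}$.
\end{thm}

\subsection{Sketch of the proof}
By the Kahn--Priddy theorem, every class in $\pi_j^s$ factors through a map $f:\R P^n\to\sph^K$. In Section \ref{sec:lift} we show that $f$ is motivic. We do so by comparing the algebraic cobordism of real quadrics with the equivariant cobordism of their complex points. This is in the spirit of \cite{Ban2}, and of the comparison over $\C$ in \cite{ABH}.

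In Section \ref{sec:reg} we represent $f$ by a regular map and show that its poles carry no stable obstruction. The tools are framed correspondences \cite{GP,EHKSY}, Quillen's rescaling trick \cite{Qui}, and Gromov's sprays \cite{Gro}, which were used for real approximation in \cite{BK}.

The poles have no real points, so a long sum of squares is isotropic near them. In Section \ref{sec:poles} we use this to remove the poles after suspension, by a strong approximation argument. In Section \ref{sec:spheres} a Hopf map takes us from $\R P^n\times\sph^L$ back to a sphere.

\section{Preliminaries}
\subsection{Preliminaries on real algebraic geometry}
Varieties are defined over $\R$ and are regarded as schemes. The letter $Y$ always denotes a variety as in Theorem \ref{thm:criterion}. A \emph{neighbourhood} is a principal open set $U\subset Y$ containing $Y(\R)$.

We write $\Sp^n$ for the affine quadric $\sum_{i=0}^nx_i^2=1$ and $\bSp^n$ for its projective closure. We write $P_n\subset\mathbb P^n$ for the quadric $\sum_{i=0}^n x_i^2=0$. Thus $\bSp^n\setminus\Sp^n\cong P_n$. The variety $D_n=\mathbb P^n\setminus P_n$ is the affine variety of matrices $xx^\intercal/|x|^2$, and $D_n(\R)=\R P^n$.

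Let $\rh(L)$ be the Radon--Hurwitz number. It depends only on the $2$-adic valuation of $L$ and tends to infinity with it. If $\rh(L)\geq m$, there is a bilinear map $\R^m\times\R^L\to\R^L$ with $|v\cdot y|=|v||y|$, in which the first basis vector acts as the identity \cite[Section 13.1]{BCR}.

An affine change of coordinates identifies $\Sp^n$ with $\{v=(v_0,\bar v):|v|^2=v_0\}$, pointed at the origin. In these \emph{shifted coordinates}, if $\rh(L)>K$, there is a morphism
\begin{equation}\label{eq:smash}
m:\Sp^K\times\Sp^L\to\Sp^{K+L},\qquad m(v,w)=(w_0v,\ v\cdot\bar w)
\end{equation}
(compare \cite{Lod}). It contracts $\Sp^K\vee\Sp^L$. The antipode of the base point has a single real preimage, at which $m$ is a local diffeomorphism. So on real points $m$ is a model of the smash product.

\begin{obs}\label{obs:hopf}
If $\rh(l)\geq p+2$, the coordinates of morphisms $\Sp^{p+l}\to\Sp^l$ generate $\cO(\Sp^{p+l})$.
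\end{obs}
\begin{proof}
For $(x,y)\in\A^{p+1}\times\A^l$ use the two maps $(|x|^2,(1,\pm x)\cdot y)$. Their sum contains $2y$. Now precompose with orthogonal transformations.
\end{proof}

A statement holds \emph{for suitable $L$} if, for every sufficiently large power of two $L_0$, it holds for all $L=L_0+L_1$ with $\rh(L_1)\geq L_0+2$. Such $L$ are divisible by $L_0$, and for fixed $L_0$ they form an arithmetic progression.

\subsection{Preliminaries on motivic homotopy theory}
We work in the stable motivic category over $\R$, put $T=\A^1/(\A^1\setminus0)$, and identify pointed varieties with their suspension spectra. For a motivic spectrum $E$ we write $E(X)$ for the mapping spectrum $\map(X_+,E)$.

Presheaves are defined on smooth affine varieties. We write $\Sing F(X)=|F(X\times\Delta^\bullet)|$, and $\Loc$ for localisation with respect to Zariski covers and $\A^1$-homotopies. Evaluation of local presheaves commutes with filtered colimits.

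Let $r$ be the colimit-preserving functor on presheaves, of spaces or of spectra, which sends $X$ to $X(\R)$. It inverts motivic equivalences and preserves finite products of presheaves of spaces. Put
\[
RE=r(E(-)).
\]
This is not the usual real realisation of $E$. If $E$ is a suspension spectrum, then $E(-)$ is locally connective, so $\Omega^\infty RE=r(\Omega^\infty E)$. Define
\[
E^\reg(Y)=\colim_U E(U),\qquad E^\tp(Y)=\map(Y(\R)_+,RE),
\]
where $U$ runs over neighbourhoods. There are natural maps $E(Y)\to E^\reg(Y)\to E^\tp(Y)$, and all three functors are exact in $E$.

\begin{defi}\label{def:motivic}
Let $E=\Sp^K$. The unit $\Sp^K\to\Omega^\infty E$ induces a map $\sph^K\to\Omega^\infty RE$. So every continuous $f:Y(\R)\to\sph^K$ has a class $[f]\in\pi_0E^\tp(Y)$. We call $f$ \emph{motivic} if $[f]$ is the image of an element of $\pi_0E(Y)$.
\end{defi}

\begin{lem}\label{lem:rigid}
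If $E$ is annihilated by a positive integer, then $E(\pt)\to RE$ is an equivalence.
\end{lem}
\begin{proof}
By the rigidity theorem \cite{AD}, $E(\pt)\simeq E(A)$ whenever $A$ is the henselisation of a smooth variety at a real point.

Let $e$ be the colimit-preserving functor from presheaves to sheaves on smooth manifolds which extends $X\mapsto X(\R)$. Then $r$ is $e$ followed by the left adjoint of the constant sheaf functor. It therefore suffices to show that $e(E(-))$ is constant.

Let $C$ be the ring of germs of smooth functions at $0\in\R^m$. For any presheaf $F$, the stalk of $eF$ there is the colimit of $F(A)$ over all local homomorphisms $A\to C$, with $A$ as above. Indeed, both sides preserve colimits, and they agree on representables because $C$ is henselian with residue field $\R$. The index category has the initial object $\R$. Hence for $F=E(-)$ the stalk is $E(\pt)$.
\end{proof}

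\section{Computation for projective spaces}\label{sec:lift}
\begin{prop}\label{prop:lift}
Let $Y=D_n$ and $0<K<n$. Every continuous map $\R P^n\to\sph^K$ is motivic.
\end{prop}

Fix a prime $\ell$. For motivic spectra $X$ and $E$, let $\Phi(X,E)$ be the cofibre of the realisation map
\[
\map(X,E)\to\map(X(\C),E(\C))^{h\mathbb Z/2}.
\]
For $E=H\F_\ell$ and its twists, realisation is the cycle map from motivic to \'etale cohomology. We give $H^{p,q}$ the \emph{degree} $2q-p$. The Milnor operations $Q_i$ lower the degree by one.

\begin{lem}\label{lem:rost}
Let $X$ be a product of projective spaces and quadrics $P_m$, $\bSp^m$. The cycle map mod $\ell$ is injective. Let $N_0$ be its cokernel and put $N_i=N_{i-1}\cap\ker Q_i$ for $i\geq1$. Then $N_i=Q_iN_{i-1}$ in nonnegative degrees. In each bidegree of nonnegative degree, $N_i=0$ for large $i$.
\end{lem}
\begin{proof}
For odd $\ell$, both cohomology groups are the Galois invariants of those of the cellular variety $X_\C$. There the cycle map inverts the class $\tau\in H^{0,1}$, so $N_0$ lies in degrees at most $-2$.

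Let $\ell=2$. Sums of squares are excellent forms. By Rost's decomposition \cite{EKM}, the Chow motives of our quadrics are sums of twists of the point and of the Rost motives $M_r$ of the forms $2^r\langle1\rangle$. For $r\leq r'$, the product $M_r\otimes M_{r'}$ is a sum of two twists of $M_r$. Twists preserve the degree. Chow correspondences commute with the $Q_i$, since they lift to algebraic cobordism. It thus suffices to treat $M_r$ and the point.

The cycle map of the point is the inclusion $\F_2[\rho,\tau]\subset\F_2[\rho,\tau^{\pm1}]$. Put $e_m=\tau^{-m-1}$ for $m\geq0$. The element $\rho^be_m$ has degree $b-2m-2$, and
\begin{equation}\label{eq:Q}
Q_i(\rho^be_m)=\begin{cases}\rho^{b+2^{i+1}-1}e_{m+2^i}&\text{if the $i$-th binary digit of $m$ is }0,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\mathcal X$ be the \v Cech nerve of the Pfister quadric of $2^r\langle1\rangle$. We use the computation of \cite{OVV,Yag1}; see also \cite[Theorem 5.3]{Yag2}. It states that $H^{*,*}(\mathcal X)/H^{*,*}(\pt)$ is a free $\F_2[\rho,\mu]$-module on the classes
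\[
Q_{i_1}\cdots Q_{i_k}(\rho^r\tau^{-1}),\qquad 0\leq i_1<\dots<i_k\leq r-2,
\]
where $\mu=Q_0\cdots Q_{r-2}(\rho^r\tau^{-1})$. By \eqref{eq:Q} these classes realise to $\rho^{\beta(m)}e_m$ for $m<2^{r-1}$. Here $\beta(m)=r+2m-\alpha(m)$, and $\alpha(m)$ is the number of binary ones of $m$. In particular $\mu=\rho^{2^r-1}\tau^{-2^{r-1}}$, and $H^{*,*}(\mathcal X)$ embeds in $\F_2[\rho,\tau^{\pm1}]$.

The triangle of \cite[Theorem 4.4]{Voe} now gives $H^{*,*}(M_r)=H^{*,*}(\mathcal X)/\mu$. Comparing monomials, this embeds in the \'etale cohomology $\F_2[\rho,\tau^{\pm1}]/\mu$. The cokernel has the basis $\rho^be_m$, where $b<\beta(m)$ for $m<2^{r-1}$, and $b<2^r-1$ for $m\geq2^{r-1}$. A basis element of nonnegative degree has $m<2^{r-1}$ and $\alpha(m)\leq r-3$.

We claim that in nonnegative degrees $N_i$ is spanned by the basis elements for which the digits $1,\dots,i$ of $m$ equal $1$. Take such an element of $N_{i-1}$; its existence forces $i\leq r-2$. If the $i$-th digit is $0$, then $\beta(m+2^i)=\beta(m)+2^{i+1}-1$, so $Q_i$ does not kill it. If that digit is $1$, then $b\geq2m+2\geq2^{i+1}$, so the element equals $Q_i(\rho^{b-2^{i+1}+1}e_{m-2^i})$. This proves the claim and the lemma for $M_r$. For the point, the same argument applies with no bound on $b$.
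\end{proof}

\begin{lem}\label{lem:MGL}
For $X$ as above, $q\in\mathbb Z$ and $s\geq0$, we have $\pi_s\Phi(X_+,T^q\wedge MGL/\ell)=0$.
\end{lem}
\begin{proof}
The spectrum $MGL/\ell$ is a sum of spectra $T^q\wedge BP/\ell$ with $q\to\infty$. The spectrum $BP/\ell$ is the limit of the $B_i=BP/(\ell,v_{i+1},v_{i+2},\dots)$. By \cite{Hoy}, $B_0=H\F_\ell$, and the boundary map of the cofibre sequence
\[
T^{\ell^i-1}\wedge B_i\xrightarrow{v_i}B_i\to B_{i-1}
\]
reduces to $Q_i$. The connectivity of $T^q$ tends to infinity with $q$, both before and after realisation. Hence $\Phi(X_+,-)$ turns the above sum into a product and commutes with the above limit. For the same reason, it takes the tower of multiplications by $v_i$ to a tower with zero limit.

Put $\Pi_s(i)=\bigoplus_q\pi_s\Phi(X_+,T^q\wedge B_i)$. We show by induction that for $s\geq0$ reduction identifies $\Pi_s(i)$ with the degree $s$ part of $N_i$. There is an exact sequence
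\[
\Pi_{s+1}(i-1)\xrightarrow{\delta}\Pi_s(i)\xrightarrow{v_i}\Pi_s(i)\to\Pi_s(i-1).
\]
The image of the last arrow lies in $N_i$. By Lemma \ref{lem:rost}, the image of $\delta$ already maps onto $N_i$. Hence $\Pi_s(i)=\operatorname{im}\delta+v_i\Pi_s(i)$, and so $v_i\Pi_s(i)=v_i^2\Pi_s(i)$. Every element of this subgroup lifts to the limit of the $v_i$-tower, so the subgroup is zero. This completes the induction.

Since $N_i$ eventually vanishes in each bidegree concerned, the lemma follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
Let $E=\Sp^K$. The class $[f]$ comes from the finite stable cohomotopy group $\pi^K_s(\R P^n)$, so it is torsion. It therefore suffices to show that the cofibre $\Psi(E)$ of $E(Y)\to E^\tp(Y)$ has torsion-free $\pi_0$. This follows if $\pi_1\Psi(E/\ell)=0$ for all primes $\ell$.

We have $E/\ell=E^+\oplus E^-$, where $E^+$ is the $\eta$-completion and $E^-$ is $\rho$-periodic. For odd $\ell$ this is Morel's splitting. For $\ell=2$ we have $E^-=0$ by \cite[Theorem 5.1]{BH}. By \cite{Bac2}, the presheaf $E^-(-)$ is $X\mapsto\map(X(\R)_+,E^-(\pt))$. So $\Psi(E^-)=0$ by Lemma \ref{lem:rigid}.

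By \cite{Man}, $E^+$ is the totalisation of $MGL^{\wedge\bullet+1}\wedge E/\ell$. The same holds after complex realisation. Each $MGL^{\wedge m}$ is a sum of spectra $T^q\wedge MGL$ with $q\to\infty$. By purity, $E$ is the fibre of a map from $\bSp^K$ to a Thom space over $P_K$. Apply the Thom isomorphism, Atiyah duality and Lemma \ref{lem:MGL}, and note that limits preserve vanishing of $\pi_s$ for all $s\geq0$. We get
\[
\pi_s\Phi(X,E^+)=0\qquad(s\geq0)
\]
when $X$ is $\pt_+$, $\mathbb P^n_+$, or a Thom space over $P_n$. Purity for $P_n\subset\mathbb P^n$ then gives $\pi_s\Phi(Y_+,E^+)=0$ for $s\geq1$.

The space $Y(\C)$ equivariantly deformation retracts onto $Y(\R)$. So the realisation map for $Y$ factors as
\[
E^+(Y)\to(E^+)^\tp(Y)\to\map\bigl(Y(\R)_+,E^+(\C)^{h\mathbb Z/2}\bigr).
\]
By Lemma \ref{lem:rigid}, the second arrow has cofibre $\map(Y(\R)_+,\Phi(\pt_+,E^+))$, whose $\pi_2$ vanishes. The cofibre of the composite has vanishing $\pi_1$. Hence $\pi_1\Psi(E^+)=0$.
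\end{proof}

\section{Motivic classes near the real locus}\label{sec:reg}
Call a motivic spectrum $E$ \emph{good} if the fibre of $E^\reg(Y)\to E^\tp(Y)$ has vanishing $\pi_0$. Good spectra are closed under extensions. For a good $E$, the map $\pi_0E^\reg(Y)\to\pi_0E^\tp(Y)$ is injective. The aim of this section is the following theorem.

\begin{thm}\label{thm:reg}
\begin{enumerate}
\item If $K$ is generic, then $\Sp^K$ is good.
\item Every motivic map $Y(\R)\to\sph^K$ is homotopic to a regular one.
\end{enumerate}
\end{thm}

\subsection{Varieties with sprays}
A smooth irreducible affine variety $H\subset\A^M$ is \emph{tame} if it is covered by open sets of the following kind: torsors under a vector bundle over $\A^q\setminus C$, where $C$ is closed of codimension at least two.

Clearing denominators gives the following form of Quillen's trick.

\begin{obs}\label{obs:rescale}
Let $X$ be smooth affine, let $d\in\cO(X)$, and let $G:X_d\times\A^m\to H$ be a morphism such that $G(-,0)$ extends to $X$. Then for large $N$ the morphism $G(x,d^Na)$ extends to $X\times\A^m$.
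\end{obs}

\begin{lem}\label{lem:spray}
Let $H$ be tame of dimension $m$. Every point lies in a principal open set $H_\varphi$ with the following property. There is a morphism $s:H\times\A^m\to H$ with $s(u,0)=u$, such that $(u,a)\mapsto(u,s(u,a))$ is an open immersion near $H_\varphi\times\{0\}$.
\end{lem}
\begin{proof}
Let $\A^q\setminus C$ be the base of a torsor containing the point. In general linear coordinates, the coordinate lines through the image of the point miss the projective closure of $C$. So there are polynomials $\psi_i$, independent of the $i$-th coordinate, which vanish on $C$ but not at that image. The shears $u_i\mapsto u_i+a_i\psi_i(u)$ preserve $\A^q\setminus C$. Their composite is triangular in $a$, so it has the required property where $\prod\psi_i\neq0$.

Choose $H_\varphi$ above this locus, with the vector bundle trivial on it. Since $H_\varphi\times\A^q$ is affine, the composite lifts to the torsor, extending the identity at $a=0$. Likewise, a basis of the bundle extends to sections of its pullback. Translating by linear combinations of these sections defines $s$ over $H_\varphi$. Now apply Observation \ref{obs:rescale}.
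\end{proof}

Fix such pairs $(\varphi_\alpha,s_\alpha)$, $1\leq\alpha\leq\nu$, whose open sets cover $H$.

\begin{lem}\label{lem:move}
Let $B$ be a Noetherian $\R$-algebra and let $I$ be an ideal contained in its Jacobson radical. If $u,v\in H(B)$ are congruent modulo $I$, then $v=s_\nu(\cdots s_1(u,a_1)\cdots,a_\nu)$ for some vectors $a_\alpha$ with entries in $I$.
\end{lem}
\begin{proof}
First consider a single pair $(\varphi,s)$. We claim that there is an $N$, depending on $B$ and $v$, such that $u\equiv v$ modulo $\varphi(v)^NI$ implies $v=s(u,a)$ with $a\equiv0$ modulo $I$.

Near the diagonal of $H_\varphi$, the inverse of the open immersion has the form
\[
a=\frac{P(u,v)(v-u)}{\varphi(u)^c+\langle P'(u,v),v-u\rangle},
\]
with a polynomial matrix $P$ and a polynomial vector $P'$. Let $N>c+1$. Then $\varphi(u)$ and $\varphi(v)$ differ by a unit. Write $v-u=\varphi(u)^Nb$ with $b\equiv0$ modulo $I$. After cancelling $\varphi(u)^c$, the formula defines a vector $a$ with entries in $\varphi(v)^{N-c}I$.

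The entries of $s(u,a)-v$ are divisible by $\varphi(v)^{N-c}$, and they vanish in $B[1/\varphi(v)]$. The $\varphi(v)$-power torsion of $B$ has bounded exponent. So these entries vanish if $N$ is large, which proves the claim.

Now put $J_\nu=0$ and $J_{\alpha-1}=J_\alpha+\varphi_\alpha(v)^{N_\alpha}I$, where $N_\alpha$ is given by the claim for $B/J_\alpha$. Then $J_0=I$. By the claim, $s_\alpha$ improves a congruence with $v$ modulo $J_{\alpha-1}$ to one modulo $J_\alpha$.
\end{proof}

\begin{prop}\label{prop:naive}
If $H$ is tame, the simplicial sets $H(X\times\Delta^\bullet)$ are Kan complexes, and $\Loc H=\Sing H$.
\end{prop}
\begin{proof}
We first establish an extension property. Let $W$ be smooth affine and let $I\subset\cO(W)$ be an ideal. Let $F:W\times\A^1\to H$ and $f:W\to H$ satisfy $f\equiv F(-,0)$ modulo $I$. We claim that there is an $F'\equiv F$ modulo $I$ with $F'(-,0)=f$.

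Apply Lemma \ref{lem:move} to $(1+I)^{-1}\cO(W)$, and apply the resulting moves to $F$. This gives such a map over $W_d\times\A^1$ for some $d\in1+I$. Rescaling the coordinate of $\A^1$ by a power of $d$ extends it to $W\times\A^1$.

An algebraic horn is the union of the hyperplanes $t_i=0$ in $\A^n$. We fill it by correcting a map on one hyperplane at a time, using $t_i$ as the coordinate of $\A^1$ and $I=(t_1\cdots t_{i-1})$. This proves the Kan property.

Next, restriction to the two ends
\[
H(X\times\A^1\times\Delta^\bullet)\to H(X\times\Delta^\bullet)^2
\]
is a Kan fibration. In a lifting problem, the two given maps on $X\times\A^n$ are joined by a chain of homotopies passing through the vertex of the horn. By the Kan property they are joined by a single homotopy. We correct it on the hyperplanes as before, multiplying $I$ by the equation of the two ends.

By \cite{AHW1}, it remains to prove Mayer--Vietoris for a cover $X=X_a\cup X_b$. By the preceding paragraph, the homotopy pullback is the simplicial set $\mathcal P$ of triples $(f_a,G,f_b)$, where $G$ is a homotopy from $f_a$ to $f_b$ over $X_{ab}$. Let $\mathcal P_N$ consist of those triples for which $G(x,b^Nt)$ extends over $X_a$ and $G(x,1-a^Nt)$ extends over $X_b$. By Observation \ref{obs:rescale}, $\mathcal P$ is the increasing union of the $\mathcal P_N$.

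Choose $\chi\in(b^N)$ with $1-\chi\in(a^N)$. The formula
\[
G\bigl(x,(1-\tau)t+\tau\chi(x)\bigr)
\]
deforms $\mathcal P_N$ within $\mathcal P$ into $H(X\times\Delta^\bullet)$, and it keeps the latter fixed. So $H(X\times\Delta^\bullet)\to\mathcal P$ is a weak equivalence.
\end{proof}

\begin{lem}\label{lem:approx}
Let $H$ be tame, let $U$ be a neighbourhood, and let $u:U\to H$ be a morphism. Let $\gamma$ be a continuous homotopy starting at $u|_{Y(\R)}$. Then $\gamma$ is uniformly approximated by chains of $\A^1$-homotopies over $U$ starting at $u$.

If $\gamma$ ends at a constant map, the chain can be made to end at that constant, after shrinking $U$.
\end{lem}
\begin{proof}
The composite $s$ of all the $s_\alpha$ is a submersion in the parameters along the zero section. So if $v$ and $v'$ are close to each other and to the compact image of $\gamma$, then $v'=s(v,a)$ with $a$ small and continuous in $(v,v')$. Subdivide $[0,1]$ finely. At each step, approximate $a$ by a polynomial map $\tilde a$ and use the homotopy $s(-,t\tilde a)$.

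In the second situation, the last map is close to a constant $v$. By Lemma \ref{lem:spray} it equals $s_\alpha(v,a)$, where $a$ is regular on a neighbourhood and small on $Y(\R)$. Append the homotopy obtained by scaling $a$.
\end{proof}

\subsection{Framed correspondences}
A smooth irreducible affine variety $\cY$ with a real base point $y_0$ is \emph{admissible} if every finite set of closed points lies in a \emph{chart}. By a chart we mean an open set which is a torsor under a vector bundle over $\A^q$ or over $\A^q\times(\A^2\setminus0)$.

Let $H_d$ be the variety of pairs $(\phi,g)$ of the following form. The first entry is a system $\phi=(\phi_1,\dots,\phi_d)$ of polynomials in $z_1,\dots,z_d$, with $\phi_i=z_i^{2d}+(\text{terms of lower total degree})$. The second is a map $g:Z(\phi)\to\cY$ from its zero scheme.

Thus $H_d$ is a Weil restriction of $\cY$ along a finite free scheme over an affine space. The Weil restrictions of the charts cover it, so $H_d$ is tame. Let $\kappa:\cY\to H_d$ send $y$ to the \'etale system $\phi_i=z_i+z_i^{2d}$, with $g=y$ at the origin and $g=y_0$ at the other points.

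\begin{prop}\label{prop:model}
Let $\cY$ be admissible. There are presheaves $\cY\to\cH_1\to\cH_2\to\cdots$ and an equivalence $\Loc\colim\cH_d\simeq\Omega^\infty\cY$ extending the unit. Each map $\cH_d\to\Omega^\infty\cY$ factors through a map $\cH_d\to H_d$ which extends $\kappa$.
\end{prop}
\begin{proof}
Let $F^{\mathrm{nfr}}(W)$ be the presheaf of normally framed correspondences to $W$. A section over $X$ consists of a finite syntomic subscheme $Z\subset\A^N_X$, a trivialisation of its conormal bundle, and a map $Z\to W$, up to increasing $N$. By \cite[Corollary 3.5.17]{EHKSY}, which builds on \cite{GP}, $\Omega^\infty W_+$ is naturally the Zariski sheafification of the group completion of $\Sing F^{\mathrm{nfr}}(W)$.

We shall twice use the following remark. A map of presheaves of sets is an equivalence after $\Sing$ if its fibres over representables have a section and are closed under linear interpolation. Indeed, these fibres are $\A^1$-contractible, and colimits are universal.

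Let $F(W)(X)$ consist of triples $(\phi,Z,g)$, up to adding the equation $z_{N+1}=0$. Here $\phi$ is any system of $N$ polynomials in $N$ variables over $X$, the subscheme $Z$ is open and closed in $Z(\phi)$ and finite over $X$, and $g:Z\to W$. A fibre of $F(W)\to F^{\mathrm{nfr}}(W)$ consists of the lifts of a given basis of the conormal bundle. So the remark applies to this map.

Let $\cH(X)$ consist of pairs $(\phi,g:Z(\phi)\to\cY)$ such that $g=y_0$ outside some $Z$ as above. We call such a $Z$ a \emph{support}. The mapping cone of $\{y_0\}_+\to\cY_+$ is a simplicial object with terms $(\cY\sqcup\{1,\dots,m\})_+$. Applying $F$ to it gives the nerve of the poset of triples $(\phi,Z,g)$, ordered by adjoining components labelled $y_0$. The connected components of this poset are directed, and they correspond to the elements of $\cH(X)$.

Hence $\Sing\cH$ is a commutative monoid whose group completion sheafifies to the quotient of $\Omega^\infty\cY_+$ by $\Omega^\infty\{y_0\}_+$. This quotient is $\Omega^\infty\cY$.

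Moreover, $\Sing\cH$ is Zariski locally connected. Over a local ring a support is semilocal, so $g$ maps it to a chart containing $y_0$. Unimodular rows over a semilocal ring are elementarily equivalent, so $g$ can be deformed to $y_0$. After that, $\phi$ can be deformed linearly to any other system. So the group completion is unnecessary, and $\Loc\cH\simeq\Omega^\infty\cY$.

Let $\cH_d$ consist of triples $(\phi,g,p)$. Here $(\phi,g)\in\cH$ has $d$ variables and degree at most $d$, and $p$ is a monic polynomial of degree $d$ such that all $p(z_i)$ vanish on some support. The transition maps add a variable and replace $p(z)$ by $zp(z)$. The map $\cY\to\cH_1$ is $y\mapsto(z_1,y,z)$. Such polynomials $p$ exist by the Cayley--Hamilton theorem, and an intersection of supports is a support. So the remark applies to $\colim\cH_d\to\cH$.

Finally, let $Z$ be a support on which the $p(z_i)$ vanish. For every $\tau$, it is open and closed in the zero scheme of the system $\phi_i+\tau p(z_i)^2$. Extend $g|_Z$ by $y_0$; the result does not depend on $Z$. At $\tau=1$ this defines the map $\cH_d\to H_d$. Varying $\tau$ gives a homotopy between $\cH_d\to H_d\to\cH$ and the projection.
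\end{proof}

\begin{prop}\label{prop:good}
The suspension spectrum of an admissible variety is good.
\end{prop}
\begin{proof}
A point of the fibre consists of a map $U\to\Omega^\infty\cY$ and a null-homotopy of its realisation $Y(\R)\to r(\Omega^\infty\cY)$. By compactness and Proposition \ref{prop:model}, both lift to some $\Loc\cH_d$, and hence to $\Loc H_d$. By Proposition \ref{prop:naive}, we may take the map to be a morphism $U\to H_d$. By Lemma \ref{lem:approx}, after shrinking $U$, the null-homotopy is homotopic relative to its ends to an algebraic one. So our point is connected to the base point of the fibre.
\end{proof}

\subsection{The case of the sphere}
\begin{lem}\label{lem:thom}
For every smooth $W$ and every $c\geq4$, the spectra $T^c\wedge W_+$ and $\Sigma^{-1}T^c\wedge W_+$ are good.
\end{lem}
\begin{proof}
Every smooth irreducible variety $\{x_1y_1+x_2y_2=P(u)\}$ with a real point is admissible. Indeed, the locus $x\neq0$ is a chart, and we can move any finite set into it. First apply
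\[
u\mapsto u+y_1a,\qquad x_1\mapsto x_1+\bigl(P(u+y_1a)-P(u)\bigr)/y_1
\]
with general $a$. At a point with $x=y=0$ we have $dP\neq0$, so this achieves $(x,y)\neq0$ on the whole set. Then apply a general element of $SO(2,2)$.

By stratification and purity, we may assume that $W$ is a transverse intersection $f_1=f_2=0$ in an affine space. Adjoin new coordinates $f_3,\dots,f_c$, so that $W=\{f=0\}\subset\A^q$ has codimension $c$. The varieties
\[
\Bigl\{\sum f_iw_i=1\Bigr\},\qquad\Bigl\{\sum f_iw_i=e(1-e)\Bigr\}
\]
are admissible by the first paragraph. The first is an affine bundle over $\A^q\setminus W$, so its suspension spectrum is $\Sigma^{-1}T^c\wedge W_+$.

In the second, the subvariety $\{f=0,\ e=0\}=W\times\A^c$ has trivial normal bundle. Its complement maps to $\A^q$ by a stable equivalence, as one sees by applying purity along the preimage of $W$. So the second suspension spectrum is $T^c\wedge W_+$. Now apply Proposition \ref{prop:good}.
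\end{proof}

The next lemma is a form of the invertibility of affine quadrics, studied in \cite{Hu,Bac1,BV}. We include a proof in the stable category.

\begin{lem}\label{lem:dual}
Let $Z=\{z_1^2+\dots+z_K^2=-1\}$. There is a cofibre sequence $\Sp^K\wedge Z_+\to\Sp^K\to T^K$.
\end{lem}
\begin{proof}
Let $V$ be a nondegenerate quadratic space of rank $K$ over a field of characteristic zero. Put $S(V)=\{x^2+|v|^2=1\}$ and $Z(V)=\{|v|^2=-1\}$. Let $\tilde Z(V)=V/Z(V)$, which is the cofibre of $Z(V)_+\to S^0$.

Stereographic projection from the base point embeds $V$ in the projective closure $\bar S(V)$, with $V\cap S(V)=V\setminus Z(V)$. The Thom collapse along the diagonal in $\bar S(V)\times V$ therefore gives a map
\[
\psi:S(V)\wedge\tilde Z(V)\to T^K.
\]
Over $\C$, its degree is the intersection number of $\R^K\cup\{\infty\}$ with the unit ball of $i\R^K$, which is $\pm1$.

We show by induction on $K$ that $\psi$ is an equivalence if the field is nonreal, or if it is $\R$ and $V$ is positive definite. This implies the lemma. The case $K=0$ is clear. For the inductive step, it suffices to check $\psi$ after smashing with the unreduced suspension $\tilde{\mathcal X}$ of the \v Cech nerve of $Z(V)$, and over the residue fields of $Z(V)$.

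After smashing with $\tilde{\mathcal X}$, the map $\psi$ becomes the composite $S(V)\to\bar S(V)\to T^K$. The cofibre of the first arrow is a Thom space over the quadric at infinity. The fibre of the second is a Thom space over the punctured cone cut out by the tangent hyperplane at $0\in V$. The form $V$ represents $-1$ over all residue fields of these two varieties, so $\tilde{\mathcal X}$ annihilates both Thom spaces.

Over a residue field of $Z(V)$, which is nonreal, write $V=\langle-1\rangle\perp-V'$. Then $Z(V)\cong S(V')$, so $\tilde Z(V)\simeq\Sigma S(V')$. Also $S(V)=\{xy=1+|v'|^2\}$. Purity along $x=0$, compared with purity for $0\in\A^1$, gives $S(V)\simeq\mathbb G_m\wedge\tilde Z(V')$. By induction, the source of $\psi$ is $T^K$. So $\psi$ is an element of rank $\pm1$ in the Grothendieck--Witt ring of a nonreal field, and hence a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
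(1) By Lemmas \ref{lem:thom} and \ref{lem:dual}, it suffices to show that $\Sp^K\wedge Z_+$ is good.

Let $2^a+3\leq K<2^{a+1}$. A residue field of $Z$ has level $s\leq2^a$, and $s$ is a power of two. Over this field $s\langle1\rangle\cong s\langle-1\rangle$. So the Witt index of $(K+1)\langle1\rangle$ is at least $K+1-s$ if $2s>K+1$, and it exceeds $(K+1)/4$ otherwise. In both cases it is at least $4$.

Stratify $Z$ by smooth varieties $W$ with trivial normal bundles, over which $\Sp^K$ has an equation $\sum_{i=1}^4x_iy_i+q=1$. Put $W'=\{q=1\}$. Purity along $x=0$ gives cofibre sequences
\[
\Sigma^{-1}T^4\wedge W_+\to\Sp^K\wedge W_+\to T^4\wedge W'_+.
\]
So $\Sp^K\wedge Z_+$ is an iterated extension of the spectra in Lemma \ref{lem:thom}.

(2) Let $\cY$ be an affine variety which is a vector bundle torsor over $\bSp^K$. It is admissible, because the complement of the tangent hyperplane at a real point of $\bSp^K$ is an affine space. Lift $\Sp^K\to\bSp^K$ to $\cY$, and regard the motivic map $f$ as a map to $\cY(\R)$.

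By Propositions \ref{prop:model} and \ref{prop:naive}, for large $d$ there is a morphism $Y\to H_d$ which is homotopic on real points to $\kappa\circ f$. By Lemma \ref{lem:approx}, we may take it close to $\kappa\circ f$. It consists of a finite flat $Z\to Y$ and a map $Z\to\cY\to\bSp^K$. The cover is \'etale over real points. There one sheet has label close to $f$, and all other sheets have labels close to $y_0$.

Let $v:Z\dashrightarrow\A^K$ be the label in stereographic coordinates centred at $y_0$. We may assume that $v$ is defined generically on every component, since otherwise $f$ is close to the constant map $\infty$. Consider the rational map
\[
u=\operatorname{Tr}_{Z/Y}(v):Y\dashrightarrow\A^K\subset\bSp^K,
\]
an analogue of Segal's electric field \cite{Seg}. Near a real point, $u$ is the label of the distinguished sheet translated by a small holomorphic vector. Translations extend to automorphisms of $\bSp^K$. Hence $u$ is regular at all real points, and it is close to $f$.
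\end{proof}

\section{Removing the poles}\label{sec:poles}
\begin{thm}\label{thm:poles}
Let $U$ be a neighbourhood and let $u:U\to\Sp^K$ be a morphism whose stable class extends to $Y$. For suitable $L$ there is a morphism $Y\times\Sp^L\to\Sp^{K+L}$ which sends $Y\times\{*\}$ to $*$ and is homotopic on real points to $F=m(u,-)$.
\end{thm}

Let $R=\cO(Y)$. By the real Nullstellensatz, we may assume that $U=Y_h$ with $h=1+\sum c_i^2$. Put
\[
Y'=\operatorname{Spec}R[z^{\pm1}]/(z^2-1+h),\qquad U'=Y'_h.
\]
Then $Y'$ is \'etale over $Y$, and $\cO(Y')$ maps to the $h$-adic completion $\hat R$.

On $Y'$ we have $-1=\sum(c_i/z)^2$. So the Radon--Hurwitz construction gives a power of two $d\geq4$ such that the sum of $d$ squares has a hyperbolic basis $\mathcal B$ over $Y'$. Take $L$ divisible by $d$ and split the last $L$ coordinates into blocks of size $d$. We regard $\mathcal B$ as a basis of the first block $V$.

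We now use unit spheres. For an isotropic vector $a$ and $b\perp a$, the Eichler transformation is
\[
\eps(a,b)v=v+\langle v,a\rangle b-\langle v,b\rangle a-\tfrac12|b|^2\langle v,a\rangle a.
\]
It is additive in $b$. We have $\eps(\tau a,b)=\eps(a,\tau b)$, and $g\eps(a,b)g^{-1}=\eps(ga,gb)$ for every isometry $g$. Products of the $\eps(a,b)$ with $a\in\mathcal B$ are called \emph{elementary}.

\subsection{The local problem}
\begin{lem}\label{lem:local}
For suitable $L$ we have $F=\gamma F'$ over $U'\times\Sp^L$, where:
\begin{enumerate}
\item $F'$ is a morphism on $Y'\times\Sp^L$ which sends $Y'\times\{*\}$ to $*$;
\item $\gamma$ is elementary, and $\gamma_0=\gamma|_{U'\times\{*\}}$ is an elementary isometry of the orthogonal complement of $*$.
\end{enumerate}
\end{lem}
\begin{proof}
Over $Y'$, the sphere $\Sp^L$ becomes the split quadric $S$, which is equivalent to $T^{L/2}$ by \cite{ADF}. The target becomes a quadric $\mathcal Q=G/G_*$, where $G$ and $G_*$ are real special orthogonal groups of Witt index $L/2$.

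For large $L$, the hypothesis says that $u\wedge S$ extends to a map $Y_+\wedge S\to\Sp^K\wedge S$ in the pointed motivic homotopy category. Composing with \eqref{eq:smash} shows that $F$ extends in the same sense to $Y'_+\wedge S\to\mathcal Q$.

We use the following facts for smooth affine $X$. By \cite[Theorems 2.4.2 and 3.3.7]{AHW2}, $\Sing\mathcal Q(X)$ is the motivic mapping space, and $\Sing G_*(X)\to\Sing G(X)\to\Sing\mathcal Q(X)$ is a fibre sequence. Moreover, every $\A^1$-homotopy in $\mathcal Q$ is obtained by acting with an $\A^1$-homotopy in $G$ starting at $1$. By \cite[Theorem 1.3]{Sta}, the identity components of $\Sing G(X)$ and $\Sing G_*(X)$ have elementary vertices.

The extension is therefore given by a morphism $F'$ on $Y'\times S$, together with a path from $F'(-,*)$ to $*$. Lifting this path to $G$ and acting on $F'$, we arrange (1).

Over $U'$ there is a path from $F'$ to $F$ whose restriction to $U'\times\{*\}$ is a null-homotopic loop. Lift it to a path in $G$ from $1$ to some $\gamma$. By the fibre sequence, $\gamma_0$ lies in the identity component of $\Sing G_*(U')$. This gives (2).
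\end{proof}

\subsection{Strong approximation}
Let $(A,M)$ be either $(\cO(Y\times\Sp^L),K+L+1)$ or $(R,K+L)$. Let $\hat A$ be the $h$-adic completion of $A$, and let $\Gamma(h^k)\subset SO_M(\hat A)$ be the congruence subgroups. They define a topology on $SO_M(\hat A_h)$. Let $\cG\subset SO_M(A_h)$ consist of the elements homotopic to the identity on real points. It is a normal subgroup of $O_M(A_h)$.

\begin{prop}\label{prop:strong}
For suitable $L$, the closure $\overline\cG$ contains all elementary elements of $SO_M(\hat A_h)$.
\end{prop}
\begin{proof}
Fix a standard basis vector $e$ outside $V$.

\emph{Step 1: approximating one transformation.} Let $c\in V\otimes\hat R_h$ be isotropic and let $P\geq1$. Choose $c'\in V\otimes R_h$ so close to $c$ that $c'\equiv c$ modulo $h^P$ and $|c'|^2\in h^{2P}R$. Multiplying $c'$ by a high power of $1-\epsilon h^{P'}$, with $P'$ large and $\epsilon>0$ small, preserves these conditions and makes $c'$ as small as we like on $Y(\R)$. So for small $\delta>0$ and $w=1-\delta h^{2P}$, we can arrange that
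\[
\sigma=(1-w^2-|c'|^2)/h^{2P}\in R
\]
is positive on $Y(\R)$.

By Schm\"udgen's theorem \cite{Sch}, a polynomial which is positive on a compact real algebraic set is a sum of squares in the coordinate ring. Write $\sigma=\sum\sigma_i^2$. If $L$ is large, there are enough further coordinates to form the unit vector
\[
v=(w,c',h^P\sigma_1,h^P\sigma_2,\dots)\equiv e+c\pmod{h^P}.
\]
On real points $v$ is close to $e$. So the product $s_vs_e$ of the two reflections lies in $\cG$. It approximates $s_{e+c}s_e=\eps(c,-2e)$.

We apply this finitely many times, with data independent of $L$. For $a\in\mathcal B$, and for $\tau$ equal to $1$, to $1/h$, or to one of finitely many generators of $R$, we obtain
\begin{equation}\label{eq:start}
\eps(a,\tau e)\in\cG\,\Gamma(h^2).
\end{equation}

\emph{Step 2: a ring of parameters.} Let $\mathcal S\subset SO_M(\hat A_h)$ be a subgroup normalised by $O_M(A)$. Put
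\[
\Lambda(\mathcal S)=\{\tau:\eps(a,\tau e)\in\mathcal S\text{ for all }a\in\mathcal B\}.
\]
It does not depend on the choice of $e$. Conjugating by opposite rotations in a coordinate plane outside $V$ shows that it is a real vector space.

Suppose that $1\in\Lambda(\mathcal S)$. We claim that $\Lambda(\mathcal S)$ is a ring. Let $\tau,\tau'\in\Lambda(\mathcal S)$, and let $b,b^*\in\mathcal B$ be a hyperbolic pair orthogonal to $a$. Conjugating $\eps(a,e)$ by $\eps(b,\tau e)$ gives $\eps(a,e-\tau b)$, so
\begin{equation}\label{eq:long}
\eps(a,\tau b)\in\mathcal S.
\end{equation}
Conjugate this by $\eps(b^*,\pm\tau'e)$ and divide the two results. We get $\eps(a,2\tau\tau'e)\in\mathcal S$, as claimed.

\emph{Step 3: the closure is open.} Take $\mathcal S=(\cG\cap SO_M(A))\Gamma(h^2)$. By \eqref{eq:start}, $\Lambda(\mathcal S)$ contains $R$ and $h^2\hat A$.

In the case $A=\cO(Y\times\Sp^L)$, let $\phi:\Sp^L\to\Sp^{L_1}$ be a morphism. Place it in coordinates outside $V$ and $e$, which is possible for large $L_0$. The reflection in the unit vector $(\phi-e)/\sqrt2$ conjugates $\eps(a,e)$ to $\eps(a,\phi)$. Conjugating by sign changes shows that all coordinates of $\phi$ lie in $\Lambda(\mathcal S)$. By Observation \ref{obs:hopf}, $\Lambda(\mathcal S)=\hat A$ in both cases.

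Now $\Gamma(h^k)/\Gamma(h^{k+1})\cong\mathfrak{so}_M\otimes A/h$ for $k\geq1$. The elements $\eps(a,h\tau e)$ with $\tau\in\hat A$, and their conjugates by permutations, generate this quotient for $k=1$. So $\cG\cap\Gamma(h)$ surjects onto it. Since $\mathfrak{so}_M$ is perfect, commutators give the same for every $k$. Hence $\Gamma(h)\subset\overline\cG$.

It follows that $\mathcal S\subset\overline\cG$. By \eqref{eq:start}, the ring $\Lambda(\overline\cG)$ also contains $1/h$, so it equals $\hat A_h$. Together with \eqref{eq:long}, this gives all the $\eps(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
In Lemma \ref{lem:local} write $\gamma=\gamma_1\gamma_0$, so that $\gamma_1$ is the identity over $U'\times\{*\}$. Use the two cases of Proposition \ref{prop:strong} to approximate $\gamma_1$ by $g_1$, and $\gamma_0$ by an isometry $g_0$ over $U$ which fixes $*$. Put
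\[
g=g_1\cdot g_1(-,*)^{-1}\cdot g_0.
\]
Let $A=\cO(Y\times\Sp^L)$. If the approximations are close enough, then $g^{-1}\gamma$ has entries in $\hat A$. So $g^{-1}F=g^{-1}\gamma F'$ has entries in $A_h\cap\hat A=A$. It sends $Y\times\{*\}$ to $*$, and it is homotopic to $F$ on real points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $E=\Sp^K$ and let $\xi\in\pi_0E(Y)$ lift $[f]$. By Theorem \ref{thm:reg}(2), $f$ is homotopic to a morphism $u:U\to\Sp^K$. The stable class of $u$ and the class $\xi|_U$ have the same image in $\pi_0E^\tp(Y)$. By Theorem \ref{thm:reg}(1), they agree after shrinking $U$. Theorem \ref{thm:poles} now gives the conclusion, in fact for suitable $L$.
\end{proof}

\section{Maps between spheres}\label{sec:spheres}
Fix $j\geq1$. Choose $n=2^a-1$ so large that $K=n-j$ is generic and $K>j+1$. We also require that $2^a$ times the tautological line bundle be trivial over $\R P^{j+1}$. Let $\pi:\sph^n\to\R P^n$ be the double cover.

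\begin{lem}\label{lem:KP}
Every element of $\pi_n(\sph^K)=\pi_j^s$ has the form $[f\circ\pi]$ for some $f:\R P^n\to\sph^K$.
\end{lem}
\begin{proof}
The transfer $\pi_j^s(\R P^\infty_+)\to\pi_j^s$ is surjective. At the prime $2$ this is the Kahn--Priddy theorem \cite{KP}, and trivial covers give all multiples of $2$. So each class is represented by a double cover $\tilde N$ of a stably framed $j$-manifold $N$, with the induced framing.

Perturb the classifying map $N\to\R P^j\subset\R P^n$ to an embedding. The tangent bundle of $\R P^n$ is stably trivial over $\R P^{j+1}$, so $N$ acquires a normal framing. Let $f$ be its Pontryagin--Thom map. The pulled-back trivialisation is defined over $\sph^{j+1}$, so over $\sph^j$ it is homotopic to the standard one, up to orientation. Hence $f\circ\pi$ represents $\pm[\tilde N]$, which suffices.
\end{proof}

\begin{prop}\label{prop:classes}
For suitable $L$, every map $\sph^{n+L}\to\sph^{K+L}$ is homotopic to a polynomial one.
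\end{prop}
\begin{proof}
Since $\pi_j^s$ is finite, it suffices to treat one class $[f\circ\pi]$. By Proposition \ref{prop:lift} and the proof of Theorem \ref{thm:criterion}, for suitable $L$ there is a morphism
\[
G:D_n\times\Sp^L\to\Sp^{K+L}
\]
which sends $D_n\times\{*\}$ to $*$ and is homotopic to $f\wedge\mathrm{id}$ on real points. Since $n<K+L-1$, the homotopy can be taken relative to $\R P^n\times\{*\}$. In shifted coordinates, write $G(p,w)$ as a polynomial with no terms free of $w$. Let $P$ bound its degree in $p$.

The polynomial $1+t+\dots+t^{2P}$ is positive on $\R$, so it equals $|B(t)|^2$ for some $B\in\C[t]$. Identify $\R^L$ with $\C^{L/2}$. For $(x,y)\in\sph^{n+L}\subset\R^{n+1}\times\R^L$, put $t=|x|^2$ and
\[
\theta(x,y)=\bigl(t^{2P+1},\ t^PB(t)\,(x\cdot y)\bigr).
\]
The second component has squared length $t^{2P+1}(1-t^{2P+1})$, so $\theta$ takes values in the shifted sphere. As $\theta$ is divisible by $t^P$, the map
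\[
(x,y)\mapsto G\bigl(xx^\intercal/t,\ \theta(x,y)\bigr)
\]
is a polynomial map $\sph^{n+L}\to\sph^{K+L}$.

To find its class, deform $G$ to $f\wedge\mathrm{id}$ and $\theta$ to the Hopf map $(t,x\cdot y)$. Both deformations keep $\{x=0\}$ at the base point. The Pontryagin manifold of the result is that of $f\circ\pi$, placed in $\sph^n\times\{0\}$. Its last $L$ normal vectors are twisted by the map $\sph^n\to O(L)$, $x\mapsto(x\cdot{-})$. This twist is null-homotopic on any proper subset of $\sph^n$. So the class is $\pm\Sigma^L[f\circ\pi]$, and a reflection corrects the sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ run over an arithmetic progression given by Proposition \ref{prop:classes}, with $\rh(L)\geq n+2$, and put $k=K+L$. It remains to pass from homotopy to approximation. We adapt the argument of Qian and Tang \cite[Section 5]{QT}, which is related to the density of polynomial loops in compact Lie groups.

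Let $\mathcal P$ be the $\mathcal C^\infty$-closure of the group of polynomial maps $\sph^{k+j}\to SO(k+1)$. Let $\mathfrak p$ consist of the maps $X:\sph^{k+j}\to\mathfrak{so}_{k+1}$ with $\exp(tX)\in\mathcal P$ for all real $t$. By the Lie product formulas, $\mathfrak p$ is a closed Lie algebra. It is invariant under conjugation by $O(k+1)$.

Let $\phi:\sph^{k+j}\to\sph^L$ be polynomial, placed in coordinates orthogonal to a basis vector $e$. Then $X=e\wedge\phi$ lies in $\mathfrak p$, because $\exp(tX)=1+(\sin t)X+(1-\cos t)X^2$. Conjugating by signed permutations gives $\phi_i\,\mathfrak{so}_{k+1}\subset\mathfrak p$ for every coordinate $\phi_i$.

The functions $\tau$ with $\tau\,\mathfrak{so}_{k+1}\subset\mathfrak p$ form a closed algebra, since $\mathfrak{so}_{k+1}$ is perfect. By Observation \ref{obs:hopf} this algebra contains all polynomials, and hence all smooth functions. So $\mathcal P$ contains every smooth null-homotopic map $\sph^{k+j}\to SO(k+1)$.

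By homotopy lifting, these maps act transitively on the smooth maps in each homotopy class $\sph^{k+j}\to\sph^k$. Each class contains a polynomial map by Proposition \ref{prop:classes}. Hence polynomial maps are dense in each class.
\end{proof}

\end{document}
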